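\documentclass{jpsj2}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newenvironment{pf}{\par\noindent\textit{Proof.}\ }{\hfill$\square$\par\medskip}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\title{Superlinear relaxation time of the two dimensional electron plasma near a sheared equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}


\kword{non-neutral plasma, point vortex, slow relaxation, kinetic blocking, adiabatic invariant, quasi-stationary state}

\abst{%
We prove lower bounds on the slow relaxation time of $N$ identical point vortices in a disc, the standard model of a strongly magnetized electron plasma. The Coulomb singularity, the mirror charges and the collective effects are all retained. For singly peaked density profiles, with time measured in bulk rotations and for any $\kappa>0$, we show that
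(i) at a stable thermal equilibrium the radial density is frozen, down to its $N^{-1/2}$ fluctuations, up to the time $N^{9/8-\kappa}$,
(ii) a small radial deviation from the equilibrium, of amplitude $\varepsilon\ge N^{-1/2}$, survives up to the time $N^{5/8-\kappa}/\varepsilon$, and
(iii) every smooth singly peaked profile, however far from equilibrium, survives up to the time $N^{5/8-\kappa}$.
Hence the relaxation time proportional to $N$, which Kawahara and Nakanishi found in simulations, cannot govern the final approach to these equilibria at large $N$. The proof constructs an adiabatic invariant for every smooth radial observable.
}

\begin{document}

\maketitle

\section{Introduction}
\label{s_intro}

A pure electron plasma in a strong magnetic field moves across the field like a system of two-dimensional (2-d) point vortices of equal circulation. The equilibrium statistics of this system goes back to Onsager,\cite{onsager} and its mean field theory is well established.\cite{jm,clmp} Much less is known about the time needed to reach the equilibrium. The system first settles into a steady state of the Euler equation, and leaves it only through effects that vanish as the number of particles $N$ grows.

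Chavanis estimated the time of this slow relaxation as $N/\log N$ bulk rotations from the diffusion of a single vortex.\cite{chavanis} Kawahara and Nakanishi simulated singly peaked states with $128\le N\le 2048$.\cite{kn} They fitted the approach of the one-body entropy to its final value by an exponential, and obtained a relaxation time proportional to $N$. They also noticed that individual vortices cross the system much sooner, and inferred that the trajectories are correlated.

Formal kinetic theory predicts a longer time. The collision term of order $1/N$ vanishes when the angular velocity is monotonic in the radius,\cite{do,chavanis,cl} which is called kinetic blocking. Fouvry and Chavanis have compared a formal equation of order $1/N^{2}$ with simulations, for a softened interaction in an imposed shear with weak collective effects.\cite{fc}

The rigorous results concern much shorter times. Estimates for the mean field limit of point vortices\cite{serfaty} reach times of order $\log N$, and the equilibrium fluctuations around a null mean flow have been described on bounded time intervals.\cite{glr} Caglioti and Rousset proved that stable states of regularized models live for a power of $N$, which is $N^{1/8}$ in the Vlasov case.\cite{cr} Duerinckx and Jabin treated a tagged vortex in a sheared equilibrium up to the time $N^{1/20}$, for smooth interactions at high temperature.\cite{dj} Bodineau and Le Bris have derived a kinetic limit for a tagged particle in a background without mutual interaction.\cite{bl} We know of no proof that the blocking holds up to the time $N$, even for a smooth interaction.

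In this paper we prove that, near equilibrium, it holds well beyond that time. We treat the unmodified model of ref.~\citen{kn}, and use no closure or weak coupling assumption. Far from equilibrium we obtain a lifetime of nearly $N^{5/8}$.

We define the model in \S\ref{s_model} and recall the statistical theories in \S\ref{s_theories}. The method is set up in \S\ref{s_method}. The results are stated in \S\ref{s_results}, proved in \S\ref{s_analyses}, and discussed in \S\ref{s_summary}. Two lemmas are proved in the appendices.

\section{Model system and its steady states}
\label{s_model}

\subsection{Equations of motion}

Let $D$ be the unit disc, whose points we regard as complex numbers. The Dirichlet Green function of $-\Delta$ and the potential of a particle's own mirror charge are
\begin{equation}
G(x,y)=\frac{1}{2\pi}\log\frac{|1-x\bar y|}{|x-y|},\qquad
G_{\rm m}(x)=\frac{1}{2\pi}\log(1-|x|^{2}).
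\end{equation}
We use the same letter for a kernel and its integral operator. Since $|1-x\bar y|\ge\max(|x-y|,1-|x|)$, we have $|\nabla^{j}G|\le C_j|x-y|^{-j}$ for $j\ge1$. The Hamiltonian is
\begin{equation}
H=\frac{1}{2N}\sum_{i\ne j}G(x_i,x_j)+\frac{1}{2N}\sum_i G_{\rm m}(x_i).
\end{equation}
With $\nabla^{\perp}=(\partial_2,-\partial_1)$, $K=\nabla_x^{\perp}G$ and $b=\frac12\nabla^{\perp}G_{\rm m}$, the particles obey
\begin{equation}
\label{m_motion}
\frac{dx_i}{dt}=\frac1N\sum_{j\ne i}K(x_i,x_j)+\frac1N b(x_i).
\end{equation}
In polar coordinates, $b\cdot\nabla=[2\pi(1-r^{2})]^{-1}\partial_\theta$. This is the model of ref.~\citen{kn} with unit total charge, so the bulk rotation time is of order one.

For almost every initial configuration the solution exists for all times, without collisions with the wall or between particles.\cite{donati} The flow $S_t$ preserves the Lebesgue measure, the energy $H$, and the angular momentum $I=\sum_iJ(x_i)$, where $J=r^{2}/2$. We write $\cL$ for the time derivative along the flow, and $\mu_t=N^{-1}\sum_i\delta_{x_i(t)}$ for the empirical density.

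\subsection{Singly peaked states}

Every radial probability density $f$ is a steady solution of the Euler equation. We call $f$ \emph{singly peaked} if it is a smooth function of $J\in[0,1/2]$ and, on this closed interval,
\begin{equation}
f>0,\qquad w\equiv-\partial_Jf>0 .
\end{equation}
Its potential is $\psi=Gf$, and its angular velocity is
\begin{equation}
\Omega=-\partial_J\psi=\frac12\int_0^1f(sJ)\,ds .
\end{equation}
Thus $\partial_J\Omega<0$ on $[0,1/2]$, and every smooth function of $J$ is a smooth function of $\Omega$.

\subsection{Linearized Euler equation}

The Euler equation linearized at $f$ acts on observables through
\begin{equation}
\cA=\Lambda\,\partial_\theta,\qquad \Lambda v=\Omega v-G(wv).
\end{equation}
The operator $\Lambda$ commutes with $\partial_\theta$, and is bounded and self-adjoint on $\cH=L^{2}(D,w\,dx)$. Hence $e^{t\cA}$ is unitary on $\cH$. On functions of several points, $\cA$ denotes the sum of these operators over the variables.

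Let $\Delta_m=\partial_r^{2}+r^{-1}\partial_r-m^{2}r^{-2}$. Differentiating $-\Delta\psi=f$ in $r$ gives
\begin{equation}
\label{m_shift}
\Delta_1(r\Omega)=-rw .
\end{equation}
It follows that $re^{\pm i\theta}$ are eigenfunctions of $\Lambda$, whose eigenvalue is the value of $\Omega$ at the wall. They form the undamped diocotron mode. We write $\Pi$ for the projection onto their orthogonal complement in $\cH$.

\section{Statistical theories for equilibrium and relaxation}
\label{s_theories}

\subsection{Equilibrium state}

The critical points of the one-body entropy at given mean field energy and angular momentum satisfy
\begin{equation}
\label{m_equil}
f_0=Z^{-1}\exp(-\beta Gf_0-\alpha J).
\end{equation}
We call such an equilibrium \emph{stable} if the second variation of the free energy is positive definite, i.e.\ if for some $c>0$
\begin{equation}
\label{m_stable}
\int\frac{u^{2}}{f_0}+\beta\int uGu\ \ge\ c\int\frac{u^{2}}{f_0}
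\qquad\text{whenever }\int u=0 .
\end{equation}
This is automatic for $\beta\ge0$. The truncated Gaussians ($\beta=0$, $\alpha>0$) are the simplest singly peaked examples.

Examples with negative temperature are $f_0=(1+B)/[\pi(1+Br^{2})^{2}]$ with $B>0$, $\alpha=0$ and $\beta=-8\pi B/(1+B)$.\cite{clmp} Here $|\beta|f_0/2$ is the area element of a cap of the unit sphere. The spectral gap $2$ of the sphere gives (\ref{m_stable}), because $G$ is compact and no first harmonic is constant outside the cap.

\subsection{Kinetic blocking}

In the formal kinetic equation of order $1/N$, two vortices exchange angular momentum only if they have the same angular velocity.\cite{do,cl} In a singly peaked state they then have the same radius, and the exchange does not alter the density. Three-body resonances remain, and are expected to act on the time scale $N^{2}$.\cite{fc} This argument assumes that higher correlations stay small over the whole time, and it treats close encounters as small perturbations. We use it only as a guide.

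\section{Perturbation method}
\label{s_method}

Let $\PP=f^{\otimes N}$ be the law of $N$ independent points with density $f$, and $\EE$ its expectation. For a kernel $k$ on $D^{n}$, let $E_jk$ be its average over the $j$-th variable with the weight $f$. We define
\begin{equation}
k^{\circ}=\prod_{j=1}^{n}(1-E_j)k,\qquad
U_n(k)=N^{-n/2}\sum_{i_1,\dots,i_n\ {\rm distinct}}k^{\circ}(x_{i_1},\dots,x_{i_n}).
\end{equation}
These are the degenerate $U$-statistics. They depend only on the symmetrization $\mathrm{Sym}\,k$, and $\EE\,U_n(k)^{2}\le C\|k\|_2^{2}$ by orthogonality. Here $\|\cdot\|_s$ is the norm of $L^{s}(D^{n})$. We call a kernel \emph{even} (\emph{odd}) if it is invariant under simultaneous rotations of its variables and keeps (changes) its sign under their simultaneous complex conjugation.

The only dynamical estimate we need is
\begin{equation}
\label{m_liouville}
\|F\circ S_t-F\|_{L^{1}(D^{N})}\le|t|\,\|\cL F\|_{L^{1}(D^{N})} .
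\end{equation}
It holds if $F$ is locally $W^{1,1}$ on the set of distinct interior points. Indeed, such an $F$ is absolutely continuous along almost every trajectory, and $S_t$ preserves the measure.

We shall add to a radial observable $\sum_ih(x_i)$ a pair correction and a triple correction that make its time derivative small. For $h=-\log f$, exponentiating the result gives an almost invariant $N$-particle density, to which we apply (\ref{m_liouville}). Estimating adiabatic invariants in mean is a device of Carati, Maiocchi and Bambusi for oscillator chains.\cite{cm,mbc} Weighted measures built from corrected energies are used for nonlinear wave equations.\cite{ot}

We write $X\lesssim Y$ if $X\le CY$ for all large $N$, with $C$ independent of $N$. A bound by $N^{\gamma+}$ means a bound by $C_\delta N^{\gamma+\delta}$ for every $\delta>0$.

\section{Results}
\label{s_results}

\subsection{Initial configurations}

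The initial positions are drawn independently from a density $f$, which is chosen in one of two ways.

In \emph{Case I}, $f$ is any fixed singly peaked density, and we put $\varepsilon=1$.

In \emph{Case II}, $f=f_0+\varepsilon g$, where $f_0$ is a stable singly peaked equilibrium and $g$ is a smooth function of $J$ with $\int g=0$. Both $\varepsilon$ and $g$ may depend on $N$, provided that each $C^{j}$ norm of $g$ stays bounded and
\begin{equation}
N^{-1/2}\le\varepsilon\le\varepsilon_0 .
\end{equation}
The constant $\varepsilon_0>0$ depends only on $f_0$ and the bounds on $g$. The choice $g=0$ is allowed.

\subsection{Lifetime of singly peaked states}

\begin{theorem}
\label{t_main}
In either case, let $\kappa>0$ and let the times $t_N$ satisfy
\begin{equation}
\label{m_time}
|t_N|\le N^{5/8-\kappa}/\varepsilon .
\end{equation}
Then the following hold as $N\to\infty$.

(a) If measurable sets $\mathcal{B}_N\subset D^{N}$ satisfy $\PP(\mathcal{B}_N)\to0$, then $\PP(S_{t_N}^{-1}\mathcal{B}_N)\to0$. In particular, $\sqrt N\,(\int h\,d\mu_{t_N}-\int hf)$ is bounded in probability for every $h\in L^{2}(D)$.

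(b) For every radial $h\in L^{2}(D)$,
\begin{equation}
\sqrt N\left(\int h\,d\mu_{t_N}-\int h\,d\mu_0\right)\to0
\quad\text{in probability.}
\end{equation}
\end{theorem}

Part (a) says that whatever is improbable for a fresh sample from $f$ is still improbable at time $t_N$. Part (b) says that the system remembers even the sampling noise in its initial radial density.

\subsection{Relaxation time}

Taking $g=0$ and $\varepsilon=N^{-1/2}$, we obtain the following.

\begin{corollary}
\label{c_equil}
Let the particles be drawn from a stable singly peaked equilibrium. The number of particles in a fixed annulus centered at the origin, whose initial fluctuation is of order $\sqrt N$, changes by $o(\sqrt N)$ in probability over any time $|t_N|\le N^{9/8-\kappa}$.
\end{corollary}

To describe the decay of a deviation that stands out of the noise, divide $D$ into finitely many fixed cells $C$ of positive area. The coarse-grained one-body entropy relative to the equilibrium is
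\begin{equation}
\delta S(t)=\sum_C\mu_t(C)\log\frac{\mu_t(C)}{f_0(C)},\qquad f_0(C)=\int_Cf_0 .
\end{equation}

\begin{corollary}
\label{c_entropy}
In Case II, let $\varepsilon=N^{-\gamma}$ with $0<\gamma<1/2$, and let $g$ be fixed with $g(C)\equiv\int_Cg\neq0$ for some cell. If $|t_N|\le N^{5/8+\gamma-\kappa}$, then $\delta S(t_N)/\delta S(0)\to1$ in probability.
\end{corollary}

\begin{pf}
By (a), $\mu_t(C)=f_0(C)+\varepsilon g(C)+O(N^{-1/2})$ in probability, both at $t=0$ and at $t=t_N$. At both times, therefore, $\varepsilon^{-2}\delta S\to\frac12\sum_Cg(C)^{2}/f_0(C)>0$.
\end{pf}

For $\gamma>3/8$ and small $\kappa$, these times are much longer than $N$. If the approach to $f_0$ followed a law $\delta S\propto\exp(-t/\tau_{\rm relax})$ with $\tau_{\rm relax}$ independent of the amplitude, we would thus have
\begin{equation}
\tau_{\rm relax}\gg N^{9/8-\kappa}\qquad\text{for every }\kappa>0 .
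\end{equation}
This excludes both $\tau_{\rm relax}\sim N$ and $\tau_{\rm relax}\sim N/\log N$.

\section{Analyses}
\label{s_analyses}

The constants in \S\ref{ss_derivative}--\S\ref{ss_triple} depend on $f$ only through its $C^{j}$ norms and the lower bounds of $f$ and $w$. They are therefore uniform in Case II if $\varepsilon_0$ is small.

\subsection{Time derivative of the fluctuations}
\label{ss_derivative}

For a kernel $k$ on $D^{n}$, put
\begin{equation}
\begin{split}
B_+k&=K(x_1,x_{n+1})\cdot\nabla_1k^{\circ},\\
B_0k&=[(n-1)K(x_1,x_2)+b(x_1)]\cdot\nabla_1k^{\circ},\\
B_-k&=E_1B_0k+E_2B_0k .
\end{split}
\end{equation}
Each term of $B_-k$ is regarded as a kernel in its $n-1$ remaining variables.

\begin{lemma}
\label{l_derivative}
Let $n=2$ or $3$, and let $k\in W^{1,p}(D^{n})$, $p>1$, be symmetric and even. Then
\begin{equation}
\begin{split}
\cL U_n(k)={}&\Bigl(1-\frac nN\Bigr)U_n(\cA k)+\frac{n}{\sqrt N}U_{n+1}(B_+k)\\
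&+\frac nNU_n(B_0k)+\frac{n}{\sqrt N}\Bigl(1-\frac{n-1}{N}\Bigr)U_{n-1}(B_-k).
\end{split}
\end{equation}
For $n=2$ the last term vanishes.
\end{lemma}

\begin{pf}
By symmetry, it suffices to differentiate the first argument and multiply by $n$.

The particles outside the $n$-tuple contribute $nN^{-n/2-1}\sum B_+k$, summed over distinct $(n+1)$-tuples. The kernel $B_+k$ is already centered in $x_2,\dots,x_n$. Its average over $x_{n+1}$ is $\Omega\,\partial_{\theta_1}k^{\circ}$. Its average over $x_1$ follows from the integration by parts
\[
\int f(x)K(x,z)\cdot\nabla v(x)\,dx=-G(w\partial_\theta v)(z).
\]
Both averages are centered in all their variables, and each leaves a free index with $N-n$ values. Since $\cA$ commutes with centering, we get the first line.

The particles inside the tuple and the mirror term contribute $nN^{-n/2-1}\sum B_0k$. We center this kernel in $x_1$ and $x_2$, which gives the second line and a term containing $E_1E_2B_0k$. The kernel $B_0k$ is odd, and so are its averages. An odd kernel of at most one variable is zero. Hence $E_1E_2B_0k=0$, and $B_-k=0$ if $n=2$.
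\end{pf}

\subsection{Pair correction}
\label{ss_pair}

Let $h$ be a smooth function of $J$. Choose a real $A\in C_c^{\infty}(\mathbb{R})$ with $\partial_Jh=A(\Omega)$, and define
\begin{equation}
\label{m_q}
q=q_A=\bigl[A(\Lambda)-A(\Omega)\bigr]w^{-1},\qquad
\Phi=\sum_ih(x_i)+\frac12U_2(q).
\end{equation}
The operator $q$ is symmetric on $L^{2}(D,dx)$, and we identify it with its kernel, which is even. For $h=\psi$ one may take $A(x)=-x$ on a large interval. Then $q=G$, and $\Phi$ is essentially the energy.

Everything constructed below is linear in $A$, and the bounds are uniform for $A$ in a bounded subset of $C_c^{\infty}(\mathbb{R})$.

\begin{lemma}
\label{l_pair}
We have $q=aG+q^{\flat}$, where $a$ is a smooth symmetric function of $J(x)$ and $J(y)$. The kernel $q^{\flat}$ vanishes when either variable is on the wall, and
\begin{equation}
\label{m_flat}
\sup_y\left(\|q^{\flat}(\cdot,y)\|_{W^{3,p}}+\|\nabla_yq^{\flat}(\cdot,y)\|_{W^{2,p}}\right)\lesssim1\qquad(1<p<2).
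\end{equation}
With $Q(x,y,z)=\mathrm{Sym}\,[K(x,z)\cdot\nabla_xq(x,y)]$,
\begin{equation}
\label{m_LPhi}
\cL\Phi=N^{-1/2}U_3(Q)+N^{-1}U_2(B_0q-\cA q).
\end{equation}
Moreover $\|\cA q\|_\infty\lesssim1$, and $\|B_0q\|_s\lesssim1$ for $s<3/2$.
\end{lemma}

\begin{pf}
Write $A(x)=\int\hat A(s)e^{isx}ds$ and apply Duhamel's formula twice to $e^{is\Lambda}$. The first order term is $aG$ with
\[
a(x,y)=-\frac{A(\Omega(x))-A(\Omega(y))}{\Omega(x)-\Omega(y)},
\]
and the remainder is
\[
q^{\flat}=-\int ds\,\hat A(s)\int_0^{s}ds_1\int_0^{s_1}ds_2\;
e^{i(s-s_1)\Omega}\,Gw\,e^{i(s_1-s_2)\Lambda}\,G\,e^{is_2\Omega}.
\]
Since $G$ maps $L^{p}$ to $L^{2}$ and to $W^{1,p}$, the two forms of Duhamel's formula bound $e^{is\Lambda}$ by $C(1+|s|)$ on $L^{p}$, and then by $C(1+|s|)^{3}$ on $W^{1,p}$. The functions $G(\cdot,y)$ and $\nabla_yG(\cdot,y)$ are bounded in $W^{1,p}$ and $L^{p}$ respectively, uniformly in $y$. The left factor $G$ gains two derivatives. This gives (\ref{m_flat}) and the boundary values.

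Next, $\cL\sum_ih(x_i)=U_2(k)$ with $k(x,y)=A(\Omega(x))\partial_{\theta_x}G(x,y)$, because this kernel is centered. As operators,
\[
\mathrm{Sym}\,k=\tfrac12\partial_\theta[A(\Omega)G-GA(\Omega)],\qquad
\cA q=\partial_\theta(\Lambda q-q\Lambda^{T}),
\]
where $\Lambda^{T}=\Omega-wG$. Since $\Lambda w^{-1}=w^{-1}\Lambda^{T}$, the part $A(\Lambda)w^{-1}$ of $q$ drops out, and
\[
\Lambda q-q\Lambda^{T}=GA(\Omega)-A(\Omega)G .
\]
Thus $\cA q=-2\,\mathrm{Sym}\,k$, which is bounded because $A(\Omega)$ is Lipschitz. Lemma~\ref{l_derivative} and $U_3(B_+q)=U_3(Q)$ now give (\ref{m_LPhi}).

It remains to bound $B_0q$. We have $\nabla_1q^{\circ}=\nabla_1q-\nabla_1E_2q$, and $E_2q$ is radial with a bounded gradient. As $K\cdot\nabla_xG=0$,
\[
K\cdot\nabla_xq=G\,K\cdot\nabla_xa+K\cdot\nabla_xq^{\flat}\in L^{s}\qquad(s<2).
\]
For the mirror term, (\ref{m_flat}) gives $|\partial_{\theta_x}q^{\flat}|\lesssim(1-|x|)^{\delta}$ for all $\delta<1$, so $b\cdot\nabla_xq^{\flat}\in L^{2}$. Finally $\partial_{\theta_x}(aG)=a\,\partial_{\theta_x}G$, and
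\[
\frac{|\partial_{\theta_x}G|}{1-|x|^{2}}
=\frac{|\mathrm{Im}(x\bar y)|\,(1-|y|^{2})}{2\pi|x-y|^{2}|1-x\bar y|^{2}}
\lesssim\frac{1}{|x-y|\,|1-x\bar y|}.
\]
For $1<s<2$, the integral over $y$ of the $s$-th power is $O((1-|x|)^{2-2s})$. This is integrable in $x$ if $s<3/2$.
\end{pf}

The two-body term of order one has cancelled exactly in (\ref{m_LPhi}). This is the kinetic blocking, with the collective effects included.

\subsection{Regularity of the three-body term}
\label{ss_three}

The individual terms of $Q$ are not square integrable, but their sum is much better behaved.

\begin{lemma}
\label{l_three}
The kernel $Q$ is odd, and bounded in $W_0^{1,p}(D^{3})$ for every $p<2$.
\end{lemma}

\begin{pf}
Oddness is clear, since $q$ is even. We use a version of the symmetrization of Delort and Schochet.\cite{delort,schochet} For constant vectors $\xi,\xi'\in\mathbb{C}$,
\[
(\xi\cdot\nabla_x+\xi'\cdot\nabla_z)G(x,z)
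=-\frac1{2\pi}\mathrm{Re}\left[\frac{\xi-\xi'}{x-z}+\frac{\xi\bar z+x\bar\xi'}{1-x\bar z}\right],
\]
and $\xi\bar z+x\bar\xi'=2\,x\cdot\xi+\xi(\bar z-\bar x)+x(\bar\xi'-\bar\xi)$. Suppose that, for some $0<\delta\le1$,
\begin{equation}
\label{m_cond}
|\xi|+|\xi'|\le M,\quad|\xi-\xi'|\le M|x-z|^{\delta},\quad|x\cdot\xi|\le M(1-|x|)^{\delta}.
\end{equation}
Then the formula and its derivative give
\begin{equation}
\label{m_cancel}
|(\xi\cdot\nabla_x+\xi'\cdot\nabla_z)\nabla^{j}G(x,z)|\lesssim M|x-z|^{\delta-1-j}\qquad(j=0,1).
\end{equation}

For a vector field $v$, put $T_v=v(x)\cdot\nabla_xG(x,z)+v(z)\cdot\nabla_zG(x,z)$. The kernel $6Q$ is the sum of $\tau(x;y,z)=K(x,z)\cdot\nabla_xq(x,y)$ over all permutations, and
\begin{equation}
\label{m_group1}
\tau(x;y,z)+\tau(z;y,x)=-T_v,\qquad v=\nabla^{\perp}q(\cdot,y).
\end{equation}
We treat the two parts of $q$ separately. For each part $v$ is tangent to the wall.

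\emph{The part $q^{\flat}$.} The six terms form three pairs of the type (\ref{m_group1}). By (\ref{m_flat}), $v$ is H\"older continuous with any exponent $\delta<1$, and $\nabla_xv$ and $\nabla_yv$ are in $L^{2}$, uniformly in $y$. A derivative of $T_v$ that falls on $G$ is $O(|x-z|^{\delta-2})$ by (\ref{m_cancel}). One that falls on $v$ is in $L^{p}$, because $\sup_x\|\nabla G(x,\cdot)\|_p<\infty$. Taking $\delta$ close to $1$, we get $T_v\in W^{1,p}$.

\emph{The part $aG$.} Let $d$ and $d'$ be the smallest and the largest distance among $x,y,z$, and let $L=\log(4/d)$. We claim that this part satisfies
\begin{equation}
\label{m_pointwise}
|Q|+d\,|\nabla Q|\lesssim L/d' .
\end{equation}
If $a$ is constant, $\tau$ is antisymmetric in $y$ and $z$, and $Q=0$. To prove (\ref{m_pointwise}) at a given configuration, we may therefore subtract a constant from $a$. We can then assume $|a|\lesssim d'$ when both arguments are within $2d'$ of $y$.

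If $d>d'/8$, each of the six terms obeys (\ref{m_pointwise}). Otherwise let $d=|x-z|\le d'/8$. The terms $\tau(y;x,z)$ and $\tau(y;z,x)$ involve only the long distances, and again obey (\ref{m_pointwise}). The other four are the pair (\ref{m_group1}) and
\[
\begin{split}
\tau(x;z,y)+\tau(z;x,y)={}&a(x,z)\,T_{K(\cdot,y)}\\
&+G(x,z)\,[K(x,y)\cdot\nabla_x+K(z,y)\cdot\nabla_z]\,a(x,z).
\end{split}
\]
The last term obeys (\ref{m_pointwise}) directly. On the convex set of points of $\bar D$ within $d'/2$ of $x$, we have
\[
|v|\lesssim L,\quad|\nabla v|\lesssim1/d',\quad|K(\cdot,y)|\lesssim1/d',\quad|\nabla K(\cdot,y)|\lesssim1/d'^{2},
\]
where $\nabla$ includes the derivatives in $y$. Hence (\ref{m_cond}) holds with $\delta=1$, with $M\lesssim L/d'$ for $v$ and $M\lesssim1/d'^{2}$ for $K(\cdot,y)$. Its third condition follows from tangency if the set meets the wall, and from $1-|x|\ge d'/2$ if it does not. Now (\ref{m_cancel}) and $|a|\lesssim d'$ give (\ref{m_pointwise}).

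The function $L/(dd')$ belongs to $L^{p}(D^{3})$ for $p<2$. The diagonals have codimension two, so the pointwise gradient is also the weak gradient. Finally, away from the diagonals each $\tau$ is continuous up to the wall. It vanishes if $y$ or $z$ is on the wall. It also vanishes if $x$ is on the wall, where $K$ is tangential and $\nabla_xq$ is normal. Thus $Q$ has zero trace.
\end{pf}

\subsection{Triple correction}
\label{ss_triple}

Because of the three-body resonances, we solve $\cA\chi=-Q$ only approximately. We need the following bound on the spectral projections $\one_{\mathcal I}(\Lambda)$, which is proved in Appendix~A.

\begin{lemma}
\label{l_spectral}
Let $0<\delta<1/2$. For every interval $\mathcal I$, every integer $m\ne0$ and every bounded $v(r)$,
\[
\|\one_{\mathcal I}(\Lambda)\,\Pi\,(ve^{im\theta})\|_2\le C_\delta|\mathcal I|^{1/2-\delta}\|v\|_\infty .
\]
\end{lemma}

Set $\lambda=N^{-1/4}$ and $\ell=N^{-1/8}$. Let $Q_\ell$ be the projection of $Q$ onto the Dirichlet eigenfunctions of $D^{3}$ with eigenvalues at most $\ell^{-2}$. It is symmetric and odd, and its angular mode numbers satisfy $|m_j|\le1/\ell$. By Lemma~\ref{l_three} and the Sobolev embedding, the extension of $Q$ by zero lies in $H^{s}(\mathbb{R}^{6})$ for all $s<1$. Thus $Q$ is in the domain of the power $s/2$ of the Dirichlet Laplacian, and
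\begin{equation}
\label{m_Ql}
\begin{gathered}
\|Q-Q_\ell\|_2\lesssim N^{0+}\ell,\qquad\|Q_\ell\|_{H^{1}}\lesssim N^{0+},\\
\|\nabla_1\nabla_2Q_\ell\|_2+\|\nabla_1\partial_{\theta_1}Q_\ell\|_2\lesssim N^{0+}/\ell .
\end{gathered}
\end{equation}
We define
\begin{equation}
\label{m_chi}
\chi_\pm=(\lambda\mp\cA)^{-1}Q_\ell=\int_0^{\infty}e^{-\lambda t}e^{\pm t\cA}Q_\ell\,dt,\qquad
\chi=\frac{\chi_+-\chi_-}{2}.
\end{equation}
The reflection $x\mapsto\bar x$ anticommutes with $\cA$, and so it maps $\chi_\pm$ to $-\chi_\mp$. Hence $\chi$ is symmetric and even.

\begin{lemma}
\label{l_triple}
The kernel $\chi$ belongs to $H_0^{1}(D^{3})$, and
\[
\|\chi\|_2\lesssim N^{1/8+},\qquad\|Q+\cA\chi\|_2\lesssim N^{-1/8+}.
\]
For every $1<s<2$,
\[
\|B_+\chi\|_s+\|B_-\chi\|_s\lesssim N^{3/8+},\qquad\|B_0\chi\|_s\lesssim N^{7/8+}.
\]
\end{lemma}

\begin{pf}
\emph{Step 1: the weight of the resonances.} Let $\mathcal E_{\lambda'}$ be the spectral projection of $-i\cA$ onto $[-\lambda',\lambda']$ in $\cH^{\otimes3}$. We claim that
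\begin{equation}
\label{m_window}
\|\mathcal E_{\lambda'}Q_\ell\|_2+\|\mathcal E_{\lambda'}\partial_{\theta_1}Q_\ell\|_2\lesssim N^{0+}\sqrt{\lambda'}\qquad(\lambda'\ge\lambda).
\end{equation}
Let $F$ be the component of $Q_\ell$ with mode numbers $(m_1,m_2,m_3)$, whose sum is zero. On it, $-i\cA=\sum_jm_j\Lambda_j$, where the subscript indicates the variable. The component $(0,0,0)$ vanishes because $Q_\ell$ is odd.

If $m_j\neq0$, we diagonalize the operator in the other two variables by the spectral theorem. We then apply Lemma~\ref{l_spectral} in the variable $j$, with $|\mathcal I|=2\lambda'/|m_j|$. For $v$ vanishing at the wall,
\[
\|v\|_\infty^{2}\le2\int|v||v'|\,dr\lesssim|m|^{-1}\|\nabla(ve^{im\theta})\|_2^{2},
\]
and so
\begin{equation}
\label{m_sector}
\|\mathcal E_{\lambda'}\Pi_jF\|_2\lesssim\lambda'^{\,1/2-\delta}|m_j|^{\delta-1}\|\nabla_jF\|_2 .
\end{equation}
If the largest $|m_j|$ is at least $2$, we use this $j$, for which $\Pi_jF=F$.

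Otherwise the mode numbers are $(1,-1,0)$ up to a permutation. Then $F$ is the sum of $\Pi_1F$, $(1-\Pi_1)\Pi_2F$, and the projection of $Q_\ell$ onto the functions $x_1\bar x_2v(r_3)$. The reflection followed by the exchange of $x_1$ and $x_2$ is unitary, fixes these functions, and changes the sign of $Q_\ell$. The last projection is therefore zero, and (\ref{m_sector}) bounds the other two parts.

Summing the squares over the components, and using $|m_1|\le\max_j|m_j|\le1/\ell$, we get (\ref{m_window}). A dyadic decomposition of the spectrum then gives
\begin{equation}
\label{m_resolvent}
\|\chi_\pm\|_2+\|\partial_{\theta_1}\chi_\pm\|_2\lesssim N^{0+}\lambda^{-1/2}.
\end{equation}
Since $Q+\cA\chi=Q-Q_\ell+\lambda(\chi_++\chi_-)/2$, the first two assertions follow.

\emph{Step 2: derivatives.} On finitely many angular modes, $\cA$ is a bounded operator on $H_0^{1}(D)$. For $\mathcal D=\partial_r$ or $r^{-1}\partial_\theta$,
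\begin{equation}
\label{m_commutator}
\mathcal D\cA v=\Omega\,\partial_\theta\mathcal Dv+[(\mathcal D\Omega)-\mathcal DGw]\,\partial_\theta v .
\end{equation}
The operator in brackets is bounded on $\cH$, and $\Omega\partial_\theta$ is skew-adjoint. Since $e^{t\cA}$ preserves the $\cH$ norm of $\partial_\theta v$, its norm on $H_0^{1}$ is at most $C(1+|t|)$, uniformly in the modes. We apply this in one or two variables in (\ref{m_chi}) and use (\ref{m_Ql}). It follows that $\chi_\pm\in H_0^{1}$ and
\begin{equation}
\label{m_second}
\|\nabla_1\nabla_2\chi\|_2+\|\nabla_1\partial_{\theta_1}\chi\|_2\lesssim N^{0+}\lambda^{-3}\ell^{-1}=N^{7/8+}.
\end{equation}
For the first derivative, apply $\mathcal D_1$ to $(\lambda\mp\cA)\chi_\pm=Q_\ell$ and take the scalar product with $\mathcal D_1\chi_\pm$. The skew-adjoint terms drop out, and (\ref{m_commutator}) and (\ref{m_resolvent}) give
\begin{equation}
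\label{m_first}
\|\nabla_1\chi_\pm\|_2\lesssim\lambda^{-1}\bigl(\|\nabla_1Q_\ell\|_2+\|\partial_{\theta_1}\chi_\pm\|_2\bigr)\lesssim N^{3/8+}.
\end{equation}
The same bounds hold for $\chi^{\circ}$.

\emph{Step 3: the singular factors.} Fix $s<s'<2$, and recall that $\sup_x\|K(x,\cdot)\|_{s'}<\infty$. The bound on $B_+\chi$ follows from (\ref{m_first}).

For the part of $B_0\chi$ containing $K$, we use H\"older's inequality in $x_2$, the embedding of $H^{1}(D)$ in every $L^{p}$ with $p<\infty$, and (\ref{m_second}). For the part containing $b$, we use Hardy's inequality $\|v/(1-r)\|_2\lesssim\|\nabla v\|_2$ with $v=\partial_{\theta_1}\chi^{\circ}$, and again (\ref{m_second}).

The part containing $b$ does not contribute to $B_-\chi$, because $E_1$ and $E_2$ both annihilate it. We split $K$ at $|x_1-x_2|=N^{-M}$. By the Cauchy--Schwarz inequality, the far part contributes at most $C\sqrt{M\log N}\,\|\nabla_1\chi\|_2$. The near part is estimated like $B_0\chi$, with the extra factor $N^{-M(2/s'-1)}$. It is negligible for large $M$.
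\end{pf}

\subsection{Almost invariant ensemble}
\label{ss_ensemble}

In Case II, let $\alpha$ and $\beta$ be those of (\ref{m_equil}). In Case I, put $\alpha=\beta=0$. Define $h_*$ by
\begin{equation}
-\log f=\beta\psi+\alpha J+h_*,
\end{equation}
and choose $A_*$ with $\partial_Jh_*=A_*(\Omega)$ as follows. In Case II, $\partial_Jh_*$ is $O(\varepsilon)$ in every $C^{j}$ norm, and we take $A_*/\varepsilon$ bounded in $C_c^{\infty}$. In Case I, $\partial_Jh_*=w/f>0$, and we take $A_*$ positive on the spectrum of $\Lambda$. Let $\Phi_*$ be given by (\ref{m_q}), and put
\[
\hat q=\beta G+q_{A_*},\qquad U=U_2(\hat q),\qquad
V=\frac\beta N\sum_i\Bigl(\frac{G_{\rm m}}2-\psi\Bigr)(x_i).
\]
The kernel $\hat q$ is itself of the form (\ref{m_q}). Since
\[
\frac1{2N}\sum_{i\ne j}G(x_i,x_j)=\frac12U_2(G)+\Bigl(1-\frac1N\Bigr)\sum_i\psi(x_i)+\text{const},
\]
we have
\begin{equation}
\label{m_gibbs}
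e^{-U/2-V}\prod_if(x_i)=\text{const}\times e^{-\beta H-\alpha I-\Phi_*}.
\end{equation}

There is a constant $0<\nu<1$ such that
\begin{equation}
\label{m_coercive}
\int u\,\hat qu\ge-\nu\int\frac{u^{2}}f\qquad\text{whenever }\int u=0 .
\end{equation}
In Case I, this holds because $1/f+\hat q=A_*(\Lambda)w^{-1}$ is positive definite. In Case II, it follows from (\ref{m_stable}) when $\varepsilon_0$ is small.

Put $R=(\log N)^{2}$ and
\begin{equation}
\bar\rho=\one_{\{|U|\le2R\}}\,e^{-U/2-V},\qquad
\|F\|_*=\bigl(\EE\,\bar\rho\,|F|^{4/3}\bigr)^{3/4}.
\end{equation}
The next lemma involves no dynamics, and is proved in Appendix~B.

\begin{lemma}
\label{l_static}
For some $c>0$, we have $\EE\,\bar\rho^{\,1+c}\lesssim1$ and $\PP(|U|\ge R)\lesssim e^{-cR}$. For $n\le4$, $4/3<s\le2$ and every kernel $k$,
\[
\|U_n(k)\|_*\lesssim N^{n(1/s-1/2)}\|k\|_s .
\]
\end{lemma}

For any $h$ as in \S\ref{ss_pair}, our adiabatic invariant is $\Phi+X$, where $X=N^{-1/2}U_3(\chi)$.

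\begin{lemma}
\label{l_invariant}
We have $\|X\|_*+(\EE X^{2})^{1/2}\lesssim N^{-3/8+}$, and
\[
\|\cL\Phi\|_*\lesssim N^{-1/2},\qquad\|\cL(\Phi+X)\|_*\lesssim N^{-5/8+}.
\]
\end{lemma}

\begin{pf}
We use Lemma~\ref{l_static} throughout. The bound on $X$ follows from $\|\chi\|_2\lesssim N^{1/8+}$. In (\ref{m_LPhi}) the first term is $O(N^{-1/2})$, since $Q\in L^{2}$. The second is $O(N^{-2/3+})$, on taking $s$ close to $3/2$. By Lemma~\ref{l_derivative},
\[
\begin{split}
\cL(\Phi+X)={}&N^{-1/2}U_3(Q+\cA\chi)+3N^{-1}U_4(B_+\chi)+3N^{-1}(1-2/N)U_2(B_-\chi)\\
&+3N^{-3/2}U_3(B_0\chi-\cA\chi)+N^{-1}U_2(B_0q-\cA q).
\end{split}
\]
We apply Lemma~\ref{l_triple} to the first four terms, with $s$ close to $2$. Their exponents are $-\frac12-\frac18$, $-1+\frac38$, $-1+\frac38$ and $-\frac32+\frac78$, all equal to $-\frac58$. The last term was estimated above.
\end{pf}

\subsection{Proof of Theorem \ref{t_main}}

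Let $X_*$ be the triple correction of $\Phi_*$. By linearity in $A_*$, the bounds of Lemma~\ref{l_invariant} hold for $\Phi_*$ and $X_*$ with an extra factor $\varepsilon$. Take a smooth $\zeta$ with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define
\[
\rho=\zeta(U/R)\,(1-\tanh X_*)\,e^{-U/2-V},\qquad F=\rho\prod_if(x_i).
\]
Then $0\le\rho\le2\bar\rho$. Also, $1/\rho$ is bounded in probability under $\PP$, because $U$, $V$ and $X_*$ are.

With $T=\tanh X_*$,
\[
\cL\bigl[(1-T)e^{-\Phi_*}\bigr]=-e^{-\Phi_*}\bigl[(1-T^{2})\cL(\Phi_*+X_*)+(T^{2}-T)\cL\Phi_*\bigr].
\]
Since $H$ and $I$ are conserved, (\ref{m_gibbs}) gives
\[
\|\cL F\|_{L^{1}}\lesssim\EE\,\bar\rho\,\Bigl(|\cL(\Phi_*+X_*)|+|T|\,|\cL\Phi_*|+\one_{\{|U|\ge R\}}|\cL U|\Bigr).
\]
The first term is $O(\varepsilon N^{-5/8+})$. By H\"older's inequality and $T^{4}\le|X_*|^{4/3}$, the second is at most
\[
\|X_*\|_*^{1/3}\|\cL\Phi_*\|_*\lesssim\varepsilon N^{-5/8+}.
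\]
For the third, Lemmas~\ref{l_derivative}--\ref{l_three} and \ref{l_static}, applied to $\hat q$, give $\|\cL U\|_*\lesssim1$. By H\"older's inequality and Lemma~\ref{l_static}, this term is then $O(e^{-c'R})$ with $c'>0$, which is smaller than any power of $N$. As $\varepsilon\ge N^{-1/2}$, we conclude from (\ref{m_liouville}) and (\ref{m_time}) that
\begin{equation}
\label{m_almost}
\|F\circ S_{\pm t_N}-F\|_{L^{1}}\le|t_N|\,\|\cL F\|_{L^{1}}\lesssim|t_N|\,\varepsilon N^{-5/8+}\to0 .
\end{equation}

\emph{Part (a).} For any measurable $\mathcal B$ and any $L>1$,
\begin{equation}
\label{m_contig}
\begin{split}
\PP(S_{t_N}^{-1}\mathcal B)&\le\PP(\rho<1/L)+L\int_{\mathcal B}F\circ S_{-t_N}\\
&\le\PP(\rho<1/L)+L\bigl[C\,\PP(\mathcal B)^{c/(1+c)}+o(1)\bigr],
\end{split}
\end{equation}
by (\ref{m_almost}) and Lemma~\ref{l_static}. Letting $N\to\infty$ and then $L\to\infty$ proves the first statement. The second follows by taking $\mathcal B_N=\{|U_1(h)|>M_N\}$ with an arbitrary sequence $M_N\to\infty$.

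\emph{Part (b).} Let $h$ first be a smooth function of $J$, with the corrections $q$ and $X$, and put
\[
\Psi=U_1(h)+N^{-1/2}\bigl[\tfrac12U_2(q)+X\bigr].
\]
This differs from $N^{-1/2}(\Phi+X)$ by a constant, so $\|\cL\Psi\|_*\lesssim N^{-9/8+}$. Applying (\ref{m_liouville}) to $F\tanh\Psi$ and to $F$, we get
\[
\EE\,\rho\,|\tanh\Psi\circ S_{t_N}-\tanh\Psi|
\le2|t_N|\bigl(\|\cL F\|_{L^{1}}+\EE\,\bar\rho\,|\cL\Psi|\bigr)\to0,
\]
since $|t_N|\le N^{9/8-\kappa}$. As $1/\rho$ and $\Psi$ are bounded in probability, $\Psi\circ S_{t_N}-\Psi\to0$ in probability. The difference $\Psi-U_1(h)$ tends to zero in probability at time $0$, and by (a) also at time $t_N$. This proves (b) for smooth $h$.

A radial $h\in L^{2}$ can be approximated by smooth functions $\tilde h$ of $J$, and $\EE\,U_1(h-\tilde h)^{2}\lesssim\|h-\tilde h\|_2^{2}$. By Chebyshev's inequality and (\ref{m_contig}), $U_1(h-\tilde h)$ is then small in probability at both times, for all large $N$. This completes the proof.\hfill$\square$

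\section{Summary and discussion}
\label{s_summary}

We have bounded the slow relaxation time of the point vortex model from below, starting from the exact equations of motion. Up to an arbitrarily small loss in the exponents, and in units of the bulk rotation time,
(i) the radial fluctuations of a stable singly peaked equilibrium persist for the time $N^{9/8}$,
(ii) a small radial deviation of amplitude $\varepsilon\ge N^{-1/2}$ persists for the time $N^{5/8}/\varepsilon$, and
(iii) an arbitrary singly peaked state persists for the time $N^{5/8}$.

The linear law of Kawahara and Nakanishi\cite{kn} is therefore not the large $N$ law for the final approach to these equilibria. This does not contradict their data. Their runs have $N\le2048$, and start from unstable rings that leave the region near the wall almost empty. Our theorem is asymptotic, and concerns independent samples from positive, strictly decreasing profiles.

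Their suggestion that the trajectories are correlated has a precise counterpart in Corollary~\ref{c_equil}. If a finite fraction of the vortices crossed a circle independently, the number inside would change by an amount of order $\sqrt N$. However the individual vortices move, their inward and outward crossings must cancel more exactly than that. The constraint comes from the invariants (\ref{m_q}). At short distance their kernel is a smooth multiple of the Coulomb energy, so even a close encounter changes them very little.

We have not reached the time $N^{2}$ predicted by the formal theory,\cite{cl,fc} and we have no upper bound on the relaxation time. For deviations of order one our bound is still below $N$. The exponent $5/8$ comes from balancing the resonant remainder $N^{-1/2}\lambda^{1/2}$ against the error $N^{-1}\lambda^{-3/2}$ of the triple correction, and we do not expect it to be sharp. The exponents of the single particle diffusion reported in ref.~\citen{kn} are not addressed here.

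\appendix

\section{Spectral estimate for the linearized flow}

We prove Lemma~\ref{l_spectral}. The absence of undamped modes with $|m|\ge2$ is classical,\cite{bdl} and much finer decay estimates are known in the plane.\cite{bcv} We need a bound in the disc that is uniform in $m$ and in the frequency. Norms of radial functions refer to the measure $r\,dr$, and a prime denotes $d/dr$.

Let $\mathcal I=[c-\lambda,c+\lambda]$, where $\lambda$ is now arbitrary. We may assume $\lambda\le1$. Take a unit vector $ze^{im\theta}$ in the range of $\one_{\mathcal I}(\Lambda)\Pi$. Put $u=wz$, $\omega=c-\Omega$ and $\phi e^{im\theta}=G(ue^{im\theta})$. Then
\begin{equation}
\label{m_rayleigh}
\omega u+w\phi=g,\qquad-\Delta_m\phi=u,\qquad\|u\|_2\lesssim1,\qquad\|g\|_2\lesssim\lambda,
\end{equation}
where the first equation defines $g$. For $|m|=1$ we also have $\int_0^1r^{2}u\,dr=0$. By duality it suffices to deduce $\|u\|_1\lesssim\lambda^{1/2-\delta}$ from these relations, for every $\delta>0$. We may take $u$ real.

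Since $\partial_J\omega$ is bounded above and below by positive constants, splitting at $|\omega|=\lambda$ gives
\begin{equation}
\label{m_split}
\|v\|_1\lesssim\lambda^{1/2}\|v\|_2+\lambda^{-1/2}\|g_1\|_2+\log(2/\lambda)\|g_2\|_\infty
\quad\text{if }\omega v=g_1+g_2 .
\end{equation}
Put $p=r\omega$. By (\ref{m_shift}), $\Delta_1p=rw$. Where $p\neq0$, eq.~(\ref{m_rayleigh}) thus becomes
\begin{equation}
\label{m_sturm}
\bigl(rp^{2}(\phi/p)'\bigr)'=(m^{2}-1)\,\omega\phi-r^{2}g .
\end{equation}

\emph{The case $|m|\ge2$.} By (\ref{m_split}), it is enough to show $\|\phi\|_\infty\lesssim\sigma\equiv\lambda^{1/2-\delta}$. The function $\phi e^{im\theta}$ is bounded in $H^{2}(D)$, hence in the H\"older class $C^{1-2\delta}$, uniformly in $m$. Since $\phi(0)=0$, the claim holds for $r\le\sqrt\lambda$.

Let $r_c\in[0,1]$ minimize $|\omega|$. If $r_c$ is an endpoint, then $\phi(r_c)=0$. Otherwise the set $\{|\omega|\le\lambda\}$ has measure at least $\lambda/C$, and lies within $C\sqrt\lambda$ of $r_c$. On it, $w\phi=g-\omega u$ has $L^{2}$ norm $O(\lambda)$. In all cases, therefore, $|\phi(r_c)|\lesssim\sigma$.

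Put $\Xi=|\phi/p|$ and $W=rp^{2}\Xi'=r(|p||\phi|'-|p|'|\phi|)$. On each side of $r_c$, Kato's inequality and (\ref{m_sturm}) give, in the sense of distributions,
\begin{equation}
\label{m_kato}
W'\ge3|\omega\phi|-r^{2}|g| .
\end{equation}
For $r\ge\sqrt\lambda$, we have $\int_0^{r}s^{2}|g|\,ds\lesssim\lambda r^{2}\le\sigma r^{3}$. Also $W(0+)=0$, and $|W(r_c\pm)|=r_c|p'(r_c)\phi(r_c)|\lesssim\sigma r_c^{3}$ if $0<r_c<1$. If $r_c=1$, then $W(1-)\le0$.

Let $\max(r_c,\sqrt\lambda)<r<1$. Integrating (\ref{m_kato}) from $r_c$ gives $W(r)\ge-C\sigma r^{3}$. Since $\Xi(1)=0$,
\[
|\phi(r)|=-r\omega(r)\int_r^{1}\frac{W\,ds}{s^{3}\omega^{2}}
\lesssim\sigma\,\omega(r)\int_r^{1}\frac{s\,ds}{\omega^{2}}\lesssim\sigma .
\]

It remains to treat $\sqrt\lambda\le r<r_c$. Integrating (\ref{m_kato}) over $(0,r)$, $(r,r_c)$ and $(0,r_c)$ gives
\[
-C\sigma r^{3}\le W(r)\le C\sigma r_c^{3},\qquad\int_0^{r_c}|\omega\phi|\,dr\lesssim\sigma r_c^{3}.
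\]
Since $|\omega(r)|\gtrsim r_c^{2}-r^{2}$, some $r_0\in(r_c/3,2r_c/3)$ has $|\phi(r_0)|\lesssim\sigma$. Moreover $|\omega(r_0)|\gtrsim r_c^{2}$, and $|\omega|\lesssim|\omega(r_0)|$ on $(0,r_c)$. We integrate $\Xi'$ from $r_0$. For $r>r_0$, the upper bound on $W$ gives
\[
|\phi(r)|\lesssim\sigma+\sigma|\omega(r)|\int_{r_0}^{r}\frac{s\,ds}{\omega^{2}}\lesssim\sigma .
\]
For $r<r_0$, the lower bound gives $|\phi(r)|\lesssim\sigma+\sigma r_c^{2}/|\omega(r_0)|\lesssim\sigma$.

\emph{The case $|m|=1$.} We use the explicit solvability found by Smith and Rosenbluth,\cite{sr} in the form of an intertwining operator as in ref.~\citen{lwz}. Put
\[
M_u(r)=\int_0^{r}s^{2}u\,ds,\qquad\Gamma=r^{3}\omega',\qquad\mathcal Tu=u-\frac{rwM_u}{\Gamma}.
\]
Then $\Gamma$ is comparable to $r^{4}$, $\Gamma'=r^{3}w$ by (\ref{m_shift}), and $\mathcal T$ is bounded on $L^{2}$ by Hardy's inequality. We have $M_u=-r^{3}(\phi/r)'$, so the integral of (\ref{m_sturm}) reads
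\[
M_g=\omega M_u+\Gamma\phi/r .
\]
This identity holds across the zeros of $p$, as one checks by differentiating it. It gives $\omega\,\mathcal Tu=\mathcal Tg$, and (\ref{m_split}) yields $\|\mathcal Tu\|_1\lesssim\lambda^{1/2}$.

Finally, $\mathcal Tu=r^{-2}\Gamma\,(M_u/\Gamma)'$ and $M_u(1)=0$, so
\[
u=\mathcal Tu-rw\int_r^{1}\frac{s^{2}\,\mathcal Tu}{\Gamma}\,ds .
\]
By Fubini's theorem $\|u\|_1\lesssim\|\mathcal Tu\|_1\lesssim\lambda^{1/2}$.\hfill$\square$

\section{Moments in the weighted ensemble}

We prove Lemma~\ref{l_static}. Related uniform bounds on the partition functions of logarithmic gases are in refs.~\citen{gr,grotto,drg}. The cutoff on $U$ lets us work with the local condition (\ref{m_coercive}) alone.

The decoupling inequality (Theorem 3.1.1 of ref.~\citen{dg}) bounds the $L^{p}$ norm of a $U$-statistic, $p\ge1$, by $C_n$ times that of the same sum with its $n$ arguments taken from independent copies $x^{(1)},\dots,x^{(n)}$ of the sample. Symmetrization and Khintchine's inequality in each argument then give
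\begin{equation}
\label{m_decouple}
\|U_n(k)\|_{L^{p}(\PP)}\le C_np^{n/2}
\Bigl\|\Bigl(N^{-n}\sum_{i_1,\dots,i_n}k^{\circ}(x^{(1)}_{i_1},\dots,x^{(n)}_{i_n})^{2}\Bigr)^{1/2}\Bigr\|_{L^{p}} .
\end{equation}

We draw two consequences. For $1\le s\le2$, the subadditivity of $x^{s/2}$ gives
\begin{equation}
\label{m_lowmoment}
\|U_n(k)\|_{L^{s}(\PP)}\lesssim N^{n(1/s-1/2)}\|k\|_s .
\end{equation}
Next let $n=2$ and $\|k\|_p\lesssim p$ for all $p\ge2$, as holds for a logarithmic singularity. The normalized double sum in (\ref{m_decouple}) is an average, over $i_1-i_2$ modulo $N$, of means of $N$ independent terms. By the Marcinkiewicz--Zygmund inequality, it differs from its expectation by $O(p^{5/2}N^{-1/2})$ in $L^{p}$. Hence
\begin{equation}
\label{m_highmoment}
\|U_2(k)\|_{L^{p}(\PP)}\le C_0\,p\,\bigl(\|k\|_2+o(1)\bigr),\qquad2\le p\le N^{1/8},
\end{equation}
where $C_0$ depends only on $\sup f$. Markov's inequality with $k=\hat q$ and $p=cR$ gives $\PP(|U|\ge R)\le e^{-cR}$ for small $c$.

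\emph{Splitting the kernel.} Fix a large $M$. Write $\hat q=q_1+q_2$, where $q_1$ is the conditional expectation of $\hat q$ under $f\otimes f$ on the products of cells of a fixed partition of $D$. By Lemma~\ref{l_pair}, the kernels $\hat q$ lie in a compact subset of $L^{2}$. A fine partition therefore makes $\|q_2\|_2$ so small, uniformly in $N$, that (\ref{m_highmoment}) implies
\begin{equation}
\label{m_tail}
\PP\bigl(2M|U_2(q_2)|>p\bigr)\le e^{-p},\qquad2\le p\le N^{1/8}.
\end{equation}
Let $\varphi=(\varphi_j)$ be an orthonormal basis in $L^{2}(f\,dx)$ of the cellwise constant functions with zero mean. These functions are bounded uniformly in $N$. Put $Y=(U_1(\varphi_j))_j$. By (\ref{m_coercive}),
\[
U_2(q_1)\ge-\nu|Y|^{2}-C,
\]
where $C$ accounts for the omitted diagonal terms.

Let $\mathcal G$ be the event that $|Y|$ and $2M|U_2(q_2)|$ are both at most $N^{1/8}$. By (\ref{m_tail}) and Hoeffding's inequality, its complement has probability $O(\exp(-N^{1/8}))$. We have $\bar\rho\le e^{R+|V|}$, and $\EE\,e^{M|V|}\lesssim1$ for each $M$ by independence. By H\"older's inequality and (\ref{m_lowmoment}), the complement of $\mathcal G$ is thus negligible in both remaining assertions. On $\mathcal G$,
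\begin{equation}
\label{m_good}
\bar\rho\lesssim e^{\nu|Y|^{2}/2}\,e^{|U_2(q_2)|/2+|V|},
\qquad\text{and}\qquad\EE\,\one_{\mathcal G}\,e^{M|U_2(q_2)|}\lesssim1 .
\end{equation}

\emph{Gaussian representation.} Let $0<\nu'<1$. For $|Y|\le N^{1/8}$,
\[
e^{\nu'|Y|^{2}/2}\lesssim\int_{|\xi|\le2N^{1/8}}e^{\xi\cdot Y-|\xi|^{2}/2\nu'}\,d\xi .
\]
Here $e^{\xi\cdot Y}\PP=Z_\xi^{N}f_\xi^{\otimes N}$, with the probability density $f_\xi=Z_\xi^{-1}f\exp(\xi\cdot\varphi/\sqrt N)$. Taylor expansion gives $Z_\xi^{N}\lesssim e^{|\xi|^{2}/2}$ and $|f_\xi-f|\lesssim|\xi|/\sqrt N$. For any $F\ge0$, therefore,
\begin{equation}
\label{m_mixture}
\EE\,\one_{\mathcal G}\,e^{\nu'|Y|^{2}/2}F\lesssim
\int_{|\xi|\le2N^{1/8}}e^{-(1/\nu'-1)|\xi|^{2}/2}\Bigl(\int Ff_\xi^{\otimes N}\Bigr)d\xi .
\end{equation}
With $F=1$, the left side is bounded for every $\nu'<1$. Together with (\ref{m_good}) and H\"older's inequality, this gives $\EE\,\bar\rho^{\,1+c}\lesssim1$ if $(1+c)\nu<1$ and $M$ is large.

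Now recenter $k^{\circ}$ with respect to $f_\xi$ in each variable. A variable averaged with $f_\xi$ yields a factor $O(|\xi|/\sqrt N)$, because $k^{\circ}$ has zero mean under $f$. Its free summation index, with the normalization, yields a factor of at most $\sqrt N$. Applying (\ref{m_lowmoment}) with $f_\xi$ to the resulting terms, we get
\[
\|U_n(k)\|_{L^{s}(f_\xi^{\otimes N})}\lesssim(1+|\xi|)^{n}N^{n(1/s-1/2)}\|k\|_s .
\]
By (\ref{m_mixture}), the bound (\ref{m_lowmoment}) then holds also for the measure $\one_{\mathcal G}\,e^{\nu|Y|^{2}/2}\,\PP$. For this measure, $e^{|U_2(q_2)|/2+|V|}$ is bounded in any prescribed $L^{p}$ if $M$ is large, by H\"older's inequality with some $\nu'\in(\nu,1)$. Since $s>4/3$, one more application of H\"older's inequality to (\ref{m_good}) gives the bound on $\|U_n(k)\|_*$.\hfill$\square$

\end{document}
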